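\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=black]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ub}{\bar U}

\begin{document}

\title{Smooth time-changes of unipotent flows on arbitrary quotients of Lorentz groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\Gamma$ be any lattice in $SO(n,1)$, $n\geq3$. We show that a smooth function which is a measurable coboundary over a unipotent flow on $SO(n,1)/\Gamma$ has a transfer function in $L^2$, and a H\"older one if $\Gamma$ is cocompact. In the cocompact case, smooth time-changes that are measurably conjugate are therefore H\"older conjugate. We also show that a generic smooth time-change is not measurably conjugate to the unperturbed flow. This holds for every irreducible lattice in a semisimple group, provided that the generator is not a minimal nilpotent element.

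The main ingredient is a sharp fourth moment bound for ergodic integrals, which we derive from the square function estimate for the cone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors, $\Gamma\subset G$ an irreducible lattice, and $\mu$ the Haar probability measure on $X=G/\Gamma$. A nonzero nilpotent $U\in\g$ generates the unipotent flow $u^t=\exp(tU)$ on $X$. Sufficiently regular time-changes of $u^t$ share many of its properties, such as mixing \cite{Mar,Rav} and absolutely continuous spectrum \cite{FU,Sim}. It is therefore natural to ask which of them are measurably conjugate to $u^t$.

The question has two parts. The first is to show that a conjugacy forces the time-change to be measurably cohomologous to a constant. Ratner \cite{R86} did this for horocycle flows. After the work of Tang \cite{Tang} and Artigiani--Flaminio--Ravotti \cite{AFR}, Lindenstrauss and Wei \cite{LW} did it for all unipotent flows that are not loosely Kronecker; see also \cite{NW}.

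The second part is to decide which smooth functions are measurable coboundaries. Representation theory detects $L^2$ coboundaries, but it does not by itself exclude a non-integrable transfer function. For horocycle flows on compact quotients the answer comes from Flaminio--Forni \cite{FF}: measurable transfer functions are continuous \cite[Lemma 4.1]{FK}, and they rarely exist. Tang \cite{Tang} found smooth functions that are not measurable coboundaries, and hence new time-changes, for $G=SO(n,1)$. His lattices are cocompact and have a sufficiently small positive Laplace eigenvalue, and his functions lie in the corresponding complementary series. We know of no earlier result for general lattices in $SO(n,1)$, $n\geq3$.

In this paper we treat all lattices in $SO(n,1)$ and all smooth functions. Here and below $SO(n,1)$ stands for the identity component. Let $C_b^\infty(X)$ be the Fr\'echet space of smooth functions all of whose Lie derivatives, of every order $\geq0$, are bounded. It equals $C^\infty(X)$ when $X$ is compact. Write
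\[S_Tf(x)=\int_0^Tf(u^tx)\,dt.\]
We call $f$ a \emph{measurable (respectively $L^2$, H\"older) coboundary} if there is a measurable (respectively $L^2$, H\"older) \emph{transfer function} $h$ with $S_Tf=h\circ u^T-h$ almost everywhere, for each $T$. The ergodic integrals $S_Tf$ of a measurable coboundary form a tight family of random variables.

\begin{thm}\label{A}
Let $G=SO(n,1)$ with $n\geq3$, let $\Gamma$ be any lattice, and let $f\in C_b^\infty(X)$. Suppose that $f$ is a measurable coboundary, or merely that $\{S_Tf\}_{T\geq1}$ is tight. Then $f$ is an $L^2$ coboundary. If $\Gamma$ is cocompact, then $f$ is a H\"older coboundary.
\end{thm}

The restriction $n\geq3$ is necessary: the statement is false on $PSL_2(\R)/PSL_2(\Z)$ (Proposition \ref{example}).

The difficulty is that, in the absence of small eigenvalues, $\|S_Tf\|_2$ typically has size $\sqrt T$, and this norm might be carried by a set of vanishing measure. We rule this out for general $G$, assuming that
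\begin{equation}\label{nonmin}
(\ad U)^2\g\neq\R U.
\end{equation}
This condition fails only if $U$ is a minimal nilpotent element of a simple factor of $\g_{\mathbf C}$. It holds for all $U$ if $G$ is $SO(n,1)$ with $n\geq3$ or a complex group, and for all $U$ of rank at least $2$ in $\mathfrak{sl}_n(\R)$. It provides a vector $V\notin\R U$ that commutes with $U$ and lies in the image of $(\ad U)^2$. We call it a \emph{shearing vector}; see Section \ref{defs} for the precise definition.

\begin{thm}\label{B}
Assume \eqref{nonmin}, let $V$ be a shearing vector, and put $k=2\dim\g+2$. For $f\in C_b^\infty(X)$ the limit
\[Q(f)=\lim_{T\to\infty}\frac1T\|S_T(V^kf)\|_2^2\]
exists, and the following hold.
\begin{enumerate}
\item $Q$ is a continuous nonnegative quadratic form of infinite rank.
\item The functions $|S_T(V^kf)|^2/T$, $T\geq1$, are uniformly integrable.
\item If $\{S_Tf\}_{T\geq1}$ is tight, then $Q(f)=0$.
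\end{enumerate}
\end{thm}

Let $\mathbf T(X)$ be the set of real $\tau\in C_b^\infty(X)$ with $\inf\tau>0$ and $\mu(\tau)=1$. The time-change $\phi^\tau_t$ is defined by $\phi^\tau_{S_t\tau(x)}(x)=u^tx$, and it preserves $\tau\,d\mu$. Combining our theorems with \cite{LW}, we obtain two corollaries.

\begin{cor}\label{generic}
Assume \eqref{nonmin}. The $\tau\in\mathbf T(X)$ for which $\phi_t^\tau$ is measurably conjugate to $u^t$ lie in a closed subspace of $C_b^\infty(X)$ of infinite codimension. In particular, for every lattice in $SO(n,1)$, $n\geq3$, the time-changes in an open dense subset of $\mathbf T(X)$ are not measurably conjugate to $u^t$.
\end{cor}
\begin{proof}
For such $\tau$, Proposition \ref{conj} shows that $\tau-1$ is a measurable coboundary. Hence $Q(\tau)=Q(\tau-1)=0$. By Theorem \ref{B}(1), the zero set of $Q$ is a closed subspace of infinite codimension.
\end{proof}

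\begin{cor}\label{class}
Let $\Gamma_1,\Gamma_2$ be lattices in $G=SO(n,1)$, $n\geq3$, and let $\tau_j\in\mathbf T(G/\Gamma_j)$. The flows $\phi_t^{\tau_1}$ and $\phi_t^{\tau_2}$ are measurably conjugate if and only if $\tau_1-\tau_2\circ\Phi$ is an $L^2$ coboundary for some affine isomorphism $\Phi:G/\Gamma_1\to G/\Gamma_2$ commuting with $u^t$. If this holds and the lattices are cocompact, then the flows are conjugate by a bi-H\"older homeomorphism.
\end{cor}
\begin{proof}
Apply Proposition \ref{conj}, Theorem \ref{A} and \eqref{converse}.
\end{proof}

Theorem \ref{A} also shows that the $L^1$ hypothesis in \cite[Theorem 1.1]{Tang} is automatic for $\tau\in\mathbf T(X)$ and $n\geq3$. Besides, by Theorem \ref{B}(2), for real $f$ every weak limit of the laws of $S_T(V^kf)/\sqrt T$ has mean $0$ and variance exactly $Q(f)$.

We do not know whether these limits are Gaussian. Two further questions remain open here: Corollary \ref{generic} for minimal nilpotent $U$, and Theorem \ref{A} for groups other than $SO(n,1)$.

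\subsection{Structure of the paper}
Section \ref{prelim} fixes notation, and Section \ref{secconj} deduces from \cite{LW} what we need about conjugacies. In Section \ref{secmoment} we prove Theorem \ref{B}. Tiny perturbations of the initial point bend a long orbit into a three-parameter family of parabolas in an orbit of $\exp(\R U+\R V)$. As a function of the parameters, the ergodic integral essentially has its Fourier transform on a cone, so the square function estimate of Guth--Wang--Zhang \cite{GWZ} applies. Its $\epsilon$-loss is removed by an induction on scales that uses the spectral gap. The geometry of the cone has appeared before in unipotent dynamics, in a different role, through projection theorems \cite{LM}.

In Section \ref{secrestr} we specialize to $SO(n,1)$ and use the vanishing of $Q$ to solve the cohomological equation away from horospherical frequency zero. In Section \ref{secrenorm} we control the low frequencies by geodesic renormalization, in the spirit of \cite{R87,Bur,FF}, and prove Theorem \ref{A}.

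\section{Preliminaries}\label{prelim}
\subsection{Definitions}\label{defs}
Complete $U$ to an $\mathfrak{sl}_2$-triple with
\[[Y,U]=U,\qquad[Y,\Ub]=-\Ub,\qquad[U,\Ub]=2Y.\]
Let $H\subset G$ be the corresponding subgroup, $\mathfrak h$ its Lie algebra, and $a^r=\exp(rY)$. Then $a^ru^ta^{-r}=u^{e^rt}$.

Condition \eqref{nonmin} says that an $H$-invariant complement of $\mathfrak h$ in $\g$ has an irreducible summand of dimension at least $3$. A \emph{shearing vector} is a highest weight vector $V$ of such a summand. It is nilpotent, and there are $\ell\geq1$ and $V',V''\in\g$ with
\[[Y,V]=\ell V,\qquad[U,V]=0,\qquad[U,V']=V,\qquad[U,V'']=2V'.\]

For $Z\in\g$ put $Zf(x)=\frac d{dt}f(\exp(tZ)x)|_{t=0}$. Then
\begin{equation}\label{Ad}
Z(f\circ g)=\big((\Ad(g)Z)f\big)\circ g\qquad(g\in G).
\end{equation}
Let $W^s$ be the $L^2$ Sobolev space defined by the Lie derivatives of order at most $s$, and $W^\infty=\bigcap_sW^s$. We shall use the interpolation inequality $\|f\|_{W^s}\ll\|f\|_2^{1-s/s'}\|f\|_{W^{s'}}^{s/s'}$ for $s<s'$. The notation $A\ll B$ means $A\leq CB$ for a constant $C$.

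The action of $H$ on the space $L^2_0$ of functions of mean zero has a spectral gap; see \cite{KM} and \cite[p.~285]{KeS}. By the decay of matrix coefficients for $SL_2(\R)$ \cite{R87}, there is $c\in(0,1)$ such that
\begin{equation}\label{mix}
\big|\langle f_1\circ u^t,f_2\rangle-\mu(f_1)\overline{\mu(f_2)}\big|\ll(1+|t|)^{-c}\|f_1\|_H\|f_2\|_H,
\end{equation}
where $\|f\|_H=\|f\|_2+\|Uf\|_2+\|Yf\|_2+\|\Ub f\|_2$. It is essential for us that only derivatives along $H$ occur.

\subsection{Spectral multipliers}
Let $N_1,\dots,N_d\in\g$ be commuting nilpotent elements. Put $n(v)=\exp\sum v_jN_j$ and $D=(D_1,\dots,D_d)$, where $D_j=-iN_j$. The spectral measure $\nu_f$ of $f\in L^2$ is defined by $\langle f\circ n(v),f\rangle=\int e^{iv\cdot\xi}d\nu_f(\xi)$. Its support is the \emph{spectrum} of $f$. For a Schwartz function $m(\xi)=\int\check m(v)e^{iv\cdot\xi}dv$, the operator $m(D)$ is given by $m(D)f=\int\check m(v)f\circ n(v)\,dv$.

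Since $\Ad n(v)$ is polynomial in $v$, \eqref{Ad} gives
\begin{equation}\label{comm}
Z\,m(D)=\sum_{|\alpha|\leq\dim\g}(\partial^\alpha m)(D)\,Z_\alpha\qquad(Z\in\g),
\end{equation}
with $Z_\alpha\in\g_{\mathbf C}$ independent of $m$. In particular, Schwartz multipliers preserve $C_b^\infty(X)$. By approximation, \eqref{comm} holds on $W^\infty$ whenever $m$ and all its derivatives are bounded, and then $m(D)$ is bounded on each $W^s$. It also follows that Lie derivatives do not enlarge the spectrum.

\subsection{Time-changes}
Let $\tau_1,\tau_2\in\mathbf T(X)$, and suppose that $\tau_1-\tau_2$ is a coboundary with transfer function $h$. A direct computation shows that
\begin{equation}\label{converse}
x\mapsto\phi^{\tau_2}_{h(x)}(x)\ \text{ conjugates }\phi_t^{\tau_1}\text{ to }\phi_t^{\tau_2},\text{ with inverse }\ x\mapsto\phi^{\tau_1}_{-h(x)}(x).
\end{equation}
If $X$ is compact and $h$ is H\"older, both maps are H\"older.

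\section{Measurable conjugacies and transfer functions}\label{secconj}
Let $X_j=G/\Gamma_j$, $j=1,2$, with $\Gamma_j$ irreducible and with Haar probability measures $\mu_j$. An \emph{even Kakutani equivalence} is a measurable isomorphism $\psi$ from a time-change of $(X_1,u^t)$, by a positive measurable function of integral $1$, to $(X_2,u^t)$. It defines a cocycle $z$ by $\psi(u^tx)=u^{z(x,t)}\psi(x)$.

\begin{thm}[{\cite[Theorem 1.1]{LW}}]\label{LWthm}
Suppose that $U$ does not lie in an ideal of $\g$ isomorphic to $\mathfrak{sl}_2(\R)$. Then the cocycle of every even Kakutani equivalence has the form $z(x,t)=t+w(u^tx)-w(x)$ with $w$ measurable.
\end{thm}

\begin{prop}\label{conj}
Assume \eqref{nonmin}, and let $\tau_j\in\mathbf T(X_j)$. If $\phi_t^{\tau_1}$ and $\phi_t^{\tau_2}$ are measurably conjugate, then there is an affine isomorphism $\Phi:X_1\to X_2$ commuting with $u^t$ such that $\tau_1-\tau_2\circ\Phi$ is a measurable coboundary.
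\end{prop}
\begin{proof}
A conjugacy $\psi$ is an even Kakutani equivalence, for the time-change $\tau_1/(\tau_2\circ\psi)$. Condition \eqref{nonmin} implies the hypothesis of Theorem \ref{LWthm}. With $w$ as in that theorem, put $\Phi(x)=u^{-w(x)}\psi(x)$.

The map $\Phi$ commutes with $u^t$ and induces the same bijection between orbits as $\psi$, so it is invertible modulo null sets. The measure $\Phi_*\mu_1$ is invariant, and it is absolutely continuous by Fubini's theorem along orbits. Hence it equals $\mu_2$. Measurable isomorphisms between ergodic unipotent flows agree almost everywhere with affine maps \cite[Corollary 6]{R90}, so $\Phi$ is affine. Finally,
\[S_t\tau_1(x)=\int_{w(x)}^{t+w(u^tx)}\tau_2(u^s\Phi(x))\,ds=S_t(\tau_2\circ\Phi)(x)+h(u^tx)-h(x),\]
where $h(x)=\int_0^{w(x)}\tau_2(u^s\Phi(x))\,ds$.
\end{proof}

\section{Effective estimates for ergodic integrals}\label{secmoment}
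In this section $V$ is a shearing vector, and multipliers refer to $D=-iV$.

\subsection{Shearing properties}
We begin with the second moment. The integration by parts below is a form of the shearing argument of \cite{Mar,FU}.

\begin{lem}\label{decay}
For $\varphi\in W^\infty$ and $t\neq0$,
\[|\langle(V\varphi)\circ u^t,V\varphi\rangle|\ll t^{-2}\|\varphi\|_2\|\varphi\|_{W^2}.\]
\end{lem}
\begin{proof}
By \eqref{Ad}, for any $\psi\in W^\infty$,
\begin{align*}
t\,(V\psi)\circ u^t&=V'(\psi\circ u^t)-(V'\psi)\circ u^t,\\
t^2(V\varphi)\circ u^t&=V''(\varphi\circ u^t)-(V''\varphi)\circ u^t-2t\,(V'\varphi)\circ u^t.
\end{align*}
Pair the second identity with $V\varphi$. The first two terms on the right contribute $O(\|\varphi\|_2\|\varphi\|_{W^2}+\|\varphi\|_{W^1}^2)$. For the last term, the first identity with $\psi=V'\varphi$ gives
\[t\langle(V'\varphi)\circ u^t,V\varphi\rangle=-t\langle(VV'\varphi)\circ u^t,\varphi\rangle=\langle(V'\varphi)\circ u^t,V'\varphi\rangle+\langle(V'V'\varphi)\circ u^t,\varphi\rangle.\]
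We conclude by interpolation.
\end{proof}

Thus $V\varphi$ has integrable correlations. By Young's inequality, for $w\in L^2(\R)$ of compact support and $T>0$,
\begin{equation}\label{L2}
\Big\|\int w(t/T)\,(V\varphi)\circ u^t\,dt\Big\|_2\ll\sqrt T\,\|w\|_{L^2(\R)}\|\varphi\|_{W^2}.
\end{equation}
Besides, the limit in Theorem \ref{B} exists, and
\begin{equation}\label{Q}
Q(f)=\int_\R\langle(V^kf)\circ u^t,V^kf\rangle\,dt\ll\|f\|_{W^{k+1}}^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}(1)]
It remains to show that the rank is infinite. Since $Q$ is the complexification of a real form, we may use complex functions.

Take a point $x_0$ with a nonperiodic orbit and a small transversal $\Sigma$ through it. Then $(t,z)\mapsto u^tz$ identifies $(-1,1)\times\Sigma$ with a flow box, on which $d\mu=dt\,dz$ for a smooth measure $dz$. Since $V\notin\R U$ commutes with $U$, after shrinking $\Sigma$ there is a smooth real function $\theta=\theta(z)$ on the box with bounded derivative and $|V\theta|\geq1$. The function $V\theta$ also depends only on $z$. Fix $b_0\in C_c^\infty((-1,1))$ of integral $1$.

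Given $t_0\geq2$, choose an open $\Sigma_0\subset\Sigma$ containing $x_0$ such that $(t,z)\mapsto u^tz$ is injective on $[-t_0-1,t_0+1]\times\Sigma_0$. For $b\in C_c^\infty(\Sigma_0)$ put
\[f_\lambda=\lambda^{-k}e^{i\lambda\theta}b_0(t)b(z).\]
As $\lambda\to\infty$ we have $V^kf_\lambda=e^{i\lambda\theta}(iV\theta)^kb_0b+O(\lambda^{-1})$. So the part $|t|\leq t_0$ of the integral \eqref{Q} converges to $\int|(V\theta)^kb|^2dz\geq\|b\|_2^2$. On the other hand,
\[\limsup_{\lambda\to\infty}\|V^{k-1}f_\lambda\|_2\|V^{k-1}f_\lambda\|_{W^2}\leq C\|b\|_2^2,\]
with $C$ independent of $t_0$, $\Sigma_0$ and $b$. By Lemma \ref{decay}, the part $|t|>t_0$ is asymptotically $O(\|b\|_2^2/t_0)$.

Fix $t_0$ large. The limits above are uniform on the unit sphere of any finite-dimensional space of functions $b$. On such a space, $b\mapsto Q(f_\lambda)$ is therefore positive definite for large $\lambda$.
\end{proof}

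\subsection{The fourth moment}
We use the following theorem.

\begin{thm}[{\cite[Theorem 1.1]{GWZ}}]\label{cone}
Let $I\subset\R\setminus\{0\}$ be a compact interval, $\epsilon>0$ and $K\geq1$. For $|j|\leq2K$, let $F_j$ be a Schwartz function on $\R^3$ whose Fourier transform is supported in the $K^{-2}$-neighborhood of
\[\{\xi\cdot(1,s,s^2):\xi\in I,\ |Ks-j|\leq1\}.\]
Then
\[\Big\|\sum_jF_j\Big\|_4\ll_{\epsilon,I}K^\epsilon\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_4.\]
\end{thm}
In \cite{GWZ} this is stated for the standard truncated light cone and any decomposition subordinate to sectors of width $R^{-1/2}$. To reach the form above, take $R\asymp K^2$, change coordinates linearly, and split the radial range into boundedly many pieces. The splitting uses the same multipliers for all $j$, so it is harmless by Minkowski's inequality.

In this subsection we fix $f=m(D)f_0$, where $f_0\in C_b^\infty(X)$ and $m$ is smooth and compactly supported in $(0,\infty)$ or in $(-\infty,0)$. Implied constants may depend on $f$. For a weight $\omega\in C_c^\infty(\R^2)$ put
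\[J_T(\omega)(x)=\iint\omega(t/T,r)\,f(a^ru^tx)\,dt\,dr.\]
The average over $r$ will make this class of integrals stable under differentiation along $H$, up to a bounded error.

\begin{prop}\label{fourth}
For every smooth $\omega$ supported in $[-2,2]^2$, we have $\|J_T(\omega)\|_4\ll_\omega\sqrt T$ for all $T>0$.
\end{prop}

Note that $f=V\varphi$ with $\varphi\in C_b^\infty(X)$. So for $\omega$ supported in $[-2,2]^2$, \eqref{L2} gives
\begin{equation}\label{J2}
\|J_T(\omega)\|_2\ll\sqrt T\,\|\omega\|_\infty.
\end{equation}
For an integer $l$ to be chosen later, define
\[A(T)=\sup\big\{L^{-1/2}\|J_L(\omega)\|_4:\ 0<L\leq T,\ \omega\in C_c^\infty((-1,1)^2),\ \|\omega\|_{C^l}\leq1\big\}.\]
Trivially $A(T)\ll\sqrt T$. Fix $\chi\in C_c^\infty((-1,1))$ with $\sum_{j\in\Z}\chi(s-j)=1$. Translating $\omega$ by $(s_0,0)$ replaces $J_L(\omega)$ by $J_L(\omega)\circ u^{s_0L}$. Translating it by $(0,r_0)$ replaces $J_L(\omega)$ by $e^{-r_0}J_{e^{r_0}L}(\omega)\circ a^{r_0}$. A partition of unity therefore gives
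\begin{equation}\label{box}
\|J_L(\omega)\|_4\ll\sqrt L\,A(10L)\,\|\omega\|_{C^l}\qquad\text{for $\omega$ supported in }[-2,2]^2.
\end{equation}

\begin{lem}\label{recursion}
There are $B,\delta>0$, independent of $l$, such that for $T\geq1$, integers $K\geq10$ and smooth $\omega$ supported in $[-2,2]^2$,
\[T^{-1/2}\|J_T(\omega)\|_4\ll_lK^B\|\omega\|_\infty+K^{-\delta}A(T)\|\omega\|_{C^{l+1}}.\]
\end{lem}
\begin{proof}
For $|j|\leq2K$ put $\omega_j(s,r)=\chi(Ks-j)\omega(s,r)$ and $b_j=J_T(\omega_j)$. Then $J_T(\omega)=\sum_jb_j$.

\smallskip\noindent\textbf{Step 1: transference to the cone.}
For $z=(z_0,z_1,z_2)\in\R^3$ put
\[g_z=\exp(z_0V+z_1V'/T+z_2V''/T^2),\qquad p_z(s)=z_0+z_1s+z_2s^2.\]
For $|t|\leq2T$ we have $u^tg_zu^{-t}=\exp(pV+E)$, where $p=p_z(t/T)$ and $|E|\ll|z|/T$.

The curve $\gamma(\theta)=\exp(\theta(pV+E))\exp(-\theta pV)$ satisfies $\gamma^{-1}\gamma'=\Ad(\exp\theta pV)E$, and $V$ is nilpotent. So $\gamma(1)$ is at distance $O((1+|z|)^{B_0}/T)$ from the identity, for some $B_0=B_0(G)$. This distance is the same for the left- and right-invariant metrics. Define
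\[F_j(z,x)=\iint\omega_j(t/T,r)\,f\big(a^r\exp(p_z(t/T)V)u^tx\big)\,dt\,dr.\]
Since $f$ is Lipschitz and $t$ ranges over an interval of length $2T/K$,
\begin{equation}\label{error}
|b_j(g_zx)-F_j(z,x)|\ll K^{-1}(1+|z|)^{B_0}\|\omega\|_\infty.
\end{equation}

For any $y\in X$ and $|r|\leq2$, the bounded function
\[v\mapsto f(a^r\exp(vV)y)=f(\exp(e^{\ell r}vV)a^ry)\]
has Fourier transform supported in a fixed compact interval $I\subset\R\setminus\{0\}$. As $p_z(s)=z\cdot(1,s,s^2)$, the Fourier transform of $F_j(\cdot,x)$ is supported in $\{\xi\cdot(1,s,s^2):\xi\in I,\ |Ks-j|\leq1\}$.

Fix a Schwartz function $\eta$ on $\R^3$ with $\|\eta\|_4=1$ and $\hat\eta$ supported in the unit ball. Put $\eta_K(z)=K^{-3/2}\eta(z/K^2)$, so that $\|\eta_K\|_4=1$. Apply Theorem \ref{cone} to $\eta_KF_j(\cdot,x)$, and integrate the fourth power over $x$. On both sides, use \eqref{error} to replace $F_j(z,x)$ by $b_j(g_zx)$. Since each $g_z$ preserves $\mu$, we obtain
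\begin{equation}\label{sq}
\|J_T(\omega)\|_4\ll_\epsilon K^\epsilon\Big\|\Big(\sum_j|b_j|^2\Big)^{1/2}\Big\|_4+K^{2B_0+\epsilon}\|\omega\|_\infty.
\end{equation}

\noindent\textbf{Step 2: the square function.}
Put $L=T/K$, $a=a^{\log L}$ and $\tilde\omega_j(s,r)=\chi(s)\omega((s+j)/K,r)$. Then $b_j\circ a=E_j\circ u^j$, where
\[E_j(y)=J_L(\tilde\omega_j)(ay)=L\iint\tilde\omega_j(s,r)f(a^rau^sy)\,ds\,dr.\]
Let $Z\in\{U,Y,\Ub\}$, and write $\Ad(u^s)Z=\alpha(s)U+\beta(s)Y+\gamma\Ub$, with $\alpha,\beta$ polynomials and $\gamma$ a constant. By \eqref{Ad}, the $Z$-derivative of $y\mapsto f(a^rau^sy)$ is
\[(\alpha\partial_s+\beta\partial_r)\big[f(a^rau^sy)\big]+\gamma e^{-r}L^{-1}(\Ub f)(a^rau^sy).\]
Integrating by parts, we get
\[ZE_j=-J_L\big(\partial_s(\alpha\tilde\omega_j)+\beta\partial_r\tilde\omega_j\big)\circ a+O(\|\omega\|_\infty).\]
Since $10L\leq T$, \eqref{box} shows that $\|E_j\|_4$ and $\|ZE_j\|_4$ are $O(M)$, where
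\[M=\sqrt L\,A(T)\|\omega\|_{C^{l+1}}+\|\omega\|_\infty.\]
Hence $\||E_j|^2\|_H\ll M^2$. Now \eqref{mix} and \eqref{J2} give
\begin{align*}
\Big\|\sum_j|b_j|^2\Big\|_2^2&=\sum_{j,j'}\big\langle|E_j|^2\circ u^{j-j'},|E_{j'}|^2\big\rangle\\
&\ll\Big(\sum_j\|E_j\|_2^2\Big)^2+K^{2-c}M^4\ll T^2\|\omega\|_\infty^4+K^{2-c}M^4.
\end{align*}
Taking fourth roots,
\[\Big\|\Big(\sum_j|b_j|^2\Big)^{1/2}\Big\|_4\ll(\sqrt T+\sqrt K)\|\omega\|_\infty+K^{-c/4}\sqrt T\,A(T)\|\omega\|_{C^{l+1}}.\]
Insert this in \eqref{sq} with $\epsilon=c/8$. The lemma follows with $\delta=c/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fourth}]
Lemma \ref{recursion} loses one derivative of $\omega$. We compensate by letting $K$ depend on the frequency of the weight.

Fix $l>2B/\delta$, and let $\omega$ be as in the definition of $A$. Mollify $\omega$ at the scales $2^{-p}$, using a compactly supported kernel whose moments of orders $1,\dots,l$ vanish. Taking differences, we obtain $\omega=\sum_{p\geq0}\omega^{(p)}$ with $\omega^{(p)}$ supported in $[-2,2]^2$ and
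\[\|\omega^{(p)}\|_\infty\ll2^{-pl},\qquad\|\omega^{(p)}\|_{C^{l+1}}\ll2^p.\]
Apply Lemma \ref{recursion} to $\omega^{(p)}$ with $K=K_0\lceil4^{p/\delta}\rceil$, where $K_0\geq10$ is an integer. Both resulting series in $p$ converge. Using the trivial bound for lengths $L\leq1$, we conclude that
\[A(T)\leq CK_0^B+CK_0^{-\delta}A(T),\]
with $C$ independent of $K_0$ and $T$. Since $A(T)$ is finite, a large $K_0$ gives $\sup_TA(T)<\infty$. Now apply \eqref{box}.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
We use the following elementary criterion. Suppose that, for every $\epsilon>0$, a family of functions lies within $L^2$-distance $\epsilon$ of a bounded subset of $L^4$. Then the squares of these functions are uniformly integrable.

\begin{proof}[Proof of (2)]
Let $f\in C_b^\infty(X)$ and $\varphi=V^{k-1}f$. Take $\chi_0\in C_c^\infty(\R)$ equal to $1$ near $0$. As $R\to\infty$, we have $\chi_0(D/R)\varphi\to\varphi$ in $W^2$. By \eqref{comm},
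\[\|\chi_0(RD)\varphi\|_{W^2}\ll R^{-(k-1)+2\dim\g}\|f\|_{W^2}\to0.\]
So $\varphi$ is a $W^2$-limit of functions $\varphi_1=m(D)\varphi$ with $m\in C_c^\infty(\R\setminus\{0\})$. Each $V\varphi_1$ is a sum of two functions to which Proposition \ref{fourth} applies.

Next, let $\psi\in C_c^\infty((-1,1))$ run through an approximate identity. Then
\[\int\psi(r)(V\varphi_1)\circ a^r\,dr=V\varphi_2,\qquad\varphi_2=\int\psi(r)e^{-\ell r}\varphi_1\circ a^r\,dr,\]
and $\varphi_2\to\varphi_1$ in $W^2$. Finally, approximate $\mathbf 1_{[0,1]}$ in $L^2(\R)$ by $w\in C_c^\infty((-2,2))$.

By \eqref{L2}, these choices can be made so that $T^{-1/2}S_T(V\varphi)$ is within $\epsilon$ in $L^2$ of
\[T^{-1/2}\int w(t/T)(V\varphi_2)\circ u^t\,dt\]
for all $T$. The latter functions are bounded in $L^4$, by Proposition \ref{fourth} with $\omega(s,r)=w(s)\psi(r)$.
\end{proof}

\begin{proof}[Proof of (3)]
For $v>0$ put $\Delta_vf=f\circ\exp(vV)-f$. Since $\exp(vV)$ preserves $\mu$ and commutes with $u^t$, the family $\{S_T(\Delta_v^kf)\}_T$ is tight. Moreover $\Delta_v^kf=v^kV^kf_v$, where
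\[f_v=\int_{[0,1]^k}f\circ\exp\big(v(\theta_1+\dots+\theta_k)V\big)\,d\theta\in C_b^\infty(X).\]
Thus $|S_T(V^kf_v)|^2/T\to0$ in measure, and by (2) also in $L^1$. Hence $Q(f_v)=0$. Let $v\to0$ and use \eqref{Q}.
\end{proof}

\section{Restriction of representations}\label{secrestr}
From now on $G=SO(n,1)$ and $d=n-1\geq2$. The eigenspaces of $\ad Y$ for the eigenvalues $-1,0,1$ are $\bar{\mathfrak n}$, $\mathfrak m\oplus\R Y$ and $\mathfrak n$. Here $\mathfrak n\cong\R^d$ is abelian and contains $U$, and $\mathfrak m\cong\mathfrak{so}(d)$ acts on $\mathfrak n$ by infinitesimal rotations.

Fix an orthonormal basis $N_1=U,N_2,\dots,N_d$ of $\mathfrak n$. Multipliers and spectral measures now refer to this basis. Each $N_j$ with $j\geq2$ is a shearing vector.

\subsection{Flat functions}
\begin{defn}
A function $f\in L_0^2$ is \emph{flat} if, for each $j\geq2$,
\[\nu_f\{|\xi_1|\leq\epsilon|\xi_j|\}=o(\epsilon)\qquad(\epsilon\to0).\]
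\end{defn}
Flat functions form a vector space. It is preserved by bounded multipliers, by composition with $a^t$, and by $G$-equivariant orthogonal projections.

Fix $j\geq2$. Let $R\in\mathfrak m$ generate the rotations of the $(N_1,N_j)$-plane, and write $(\xi_1,\xi_j)=(r\cos\theta,r\sin\theta)$. By ergodicity, spectral measures in $L^2_0$ give no mass to $\{r=0\}$. The rotations shift $\theta$ and commute with $r$. So Mackey's imprimitivity theorem gives an identification
\begin{equation}\label{model}
L_0^2\cong L^2(\R/2\pi\Z;\mathcal K),\qquad R=\partial_\theta,\quad D_1=r\cos\theta,\quad D_j=r\sin\theta,
\end{equation}
where $r$ is a positive injective self-adjoint operator on a Hilbert space $\mathcal K$. If $f,Rf\in L_0^2$, then $\theta\mapsto f(\theta)$ is continuous. The flatness condition for the index $j$ then says exactly that $f(\pm\pi/2)=0$.

\begin{lem}\label{vanish}
Suppose that $g,Rg\in L_0^2$, and that $t\mapsto\langle g\circ u^t,g\rangle$ is integrable with integral zero. Then $g(\pm\pi/2)=0$.
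\end{lem}
\begin{proof}
The spectral measure of $g$ for $U$ has a continuous density that vanishes at $0$. Hence $\nu_g\{|\xi_1|\leq\epsilon\}=o(\epsilon)$. For any $\Lambda>0$ it follows that
\[\int_{|\cos\theta|\leq\epsilon/\Lambda}\|\mathbf 1_{r\leq\Lambda}\,g(\theta)\|^2d\theta=o(\epsilon).\]
By continuity $\mathbf 1_{r\leq\Lambda}\,g(\pm\pi/2)=0$. Let $\Lambda\to\infty$.
\end{proof}

\begin{cor}\label{tightflat}
If $f\in C_b^\infty(X)$ and $\{S_Tf\}_{T\geq1}$ is tight, then $f$ has mean zero and is flat.
\end{cor}
\begin{proof}
The mean is zero by the ergodic theorem. By Theorem \ref{B}(3) with $V=N_j$, \eqref{Q} and Lemma \ref{vanish}, the function $N_j^kf=(ir\sin\theta)^kf$ vanishes at $\pm\pi/2$. Since $r$ is injective, so does $f$.
\end{proof}

\subsection{The cohomological equation}
The next proof compares correlations in forward and backward time, as in the argument of Katok--Spatzier \cite{KS}.

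\begin{prop}\label{divide}
Let $g\in W^\infty$ be flat, with spectrum in $\{|\xi|\geq1/3\}$. Then there is a unique $w=U^{-1}g\in W^\infty\cap L^2_0$ with $Uw=g$, and it has the same spectrum as $g$. For every $s$ there is $s'$ such that $\|w\|_{W^s}\ll_s\|g\|_{W^{s'}}$.
\end{prop}
\begin{proof}
Uniqueness follows from ergodicity. Using \eqref{comm} and a partition of unity that is homogeneous of degree zero on $\{|\xi|\geq1/3\}$, we may assume that the spectrum of $g$ lies in
\[\Omega=\{|\xi_j|\geq c_0\max(1,|\xi|)\}\]
for some $j$ and a fixed $c_0>0$. If $j=1$, apply a multiplier with bounded derivatives that equals $1/(i\xi_1)$ on $\Omega$.

Let $j\geq2$, and use \eqref{model}. Put $|\gamma|_l=\sum_{l'\leq l}\|R^{l'}\gamma\|_2$. Let $\mathcal E$ be the space of $\gamma\in L_0^2$ with spectrum in $\Omega$ and all $|\gamma|_l$ finite. On $\Omega$ we have $r\geq c_0$ and $|\sin\theta|\geq c_0$. Integrating by parts in $\int\langle e^{itr\cos\theta}\gamma(\theta),\varphi(\theta)\rangle\,d\theta$ therefore gives
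\begin{equation}\label{rapid}
|\langle\gamma\circ u^t,\varphi\rangle|\ll_l(1+|t|)^{-l}|\gamma|_l|\varphi|_l\qquad(\gamma\in\mathcal E).
\end{equation}
If $\gamma\in\mathcal E$ vanishes at $\pm\pi/2$, then by Taylor's formula
\begin{equation}\label{hardy}
U^{-1}\gamma=\frac{\gamma}{ir\cos\theta}\in\mathcal E,\qquad|U^{-1}\gamma|_l\ll_l|\gamma|_{l+2}.
\end{equation}
In particular $w=U^{-1}g\in\mathcal E$.

We claim that, for every $P$ in the enveloping algebra, the distribution $Pw$ lies in $\mathcal E$ and each $|Pw|_l$ is bounded by a Sobolev norm of $g$. The map $P\mapsto UP-PU$ is locally nilpotent, and we argue by induction on the number of its iterates needed to annihilate $P$. By the induction hypothesis,
\[\gamma:=U(Pw)=Pg+(UP-PU)w\in\mathcal E,\]
with the required bounds.

Let $\varphi\in C_c^\infty(X)$. By \eqref{Ad}, $\langle(Pw)\circ u^t,\varphi\rangle$ is a finite sum of terms $t^p\langle w\circ u^t,P_p\varphi\rangle$, with $P_p$ in the enveloping algebra. By \eqref{rapid}, it tends to $0$ as $t\to\pm\infty$. Its derivative is $\langle\gamma\circ u^t,\varphi\rangle$, so
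\[\int_\R\langle\gamma\circ u^t,\varphi\rangle\,dt=0.\]
The space $C_c^\infty(X)$ is a core for $R^2$. By \eqref{rapid} with $l=2$, the last identity therefore also holds for $\varphi=\gamma$. Lemma \ref{vanish} shows that $\gamma$ vanishes at $\pm\pi/2$, so \eqref{hardy} applies. The distribution $Pw-U^{-1}\gamma$ is $u^t$-invariant, and its correlations with test functions tend to zero. Hence $Pw=U^{-1}\gamma$, and the claim follows from \eqref{hardy}.
\end{proof}

\subsection{Unitary representations of $SO(n,1)$}
For $0<\kappa<d/2$, let $\pi_\kappa$ be the spherical complementary series with Laplace eigenvalue $\kappa(d-\kappa)$. We need the following known facts.
\begin{enumerate}
\item[(a)] Every nontrivial irreducible unitary representation of $G$, other than the $\pi_\kappa$ with $\kappa<1$, has a dense set of vectors whose matrix coefficients lie in $L^p(G)$ for all $p>d$. This follows from Hirai's classification \cite{Hir}; see also \cite[Section 3]{MO}.
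\item[(b)] If all irreducible components of a unitary representation $\pi$ have the property in (a), then for smooth vectors $\varphi$ and every $\epsilon>0$,
\[|\langle\pi(g)\varphi,\varphi\rangle|\ll_{\varphi,\epsilon}e^{-(1-\epsilon)\dist(o,go)}.\]
Here $o$ is a base point of hyperbolic space. See \cite[Theorem 2.1]{Sha} and \cite{Cow}.
\item[(c)] The part of $L^2(X)$ made of the representations $\pi_\kappa$ is a finite direct sum \cite{LP}.
\item[(d)] In the noncompact picture, the smooth vectors of $\pi_\kappa$ are functions $F$ on $\R^d$ with $|F(v)|\ll(1+|v|)^{-2(d-\kappa)}$. The group $\exp\mathfrak n$ acts by translations, and $\|F\|^2$ is a constant multiple of $\int|\hat F(\xi)|^2|\xi|^{2\kappa-d}d\xi$.
\end{enumerate}

\begin{lem}\label{low}
If $f\in W^\infty$ is flat, then $\nu_f\{|\xi|\leq\lambda\}\ll_{f,\epsilon}\lambda^{2-\epsilon}$ for $0<\lambda\leq1$ and every $\epsilon>0$.
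\end{lem}
\begin{proof}
By (a) and (c), we may assume that $f$ lies either in a representation as in (b), or in a single $\pi_\kappa$ with $\kappa<1$.

In the first case we use $\dist(o,n(v)o)=2\log(1+|v|)+O(1)$. Majorize the indicator function of the unit ball by a function whose Fourier transform is bounded and supported in the unit ball. Since $d\geq2$, we get
\[\nu_f\{|\xi|\leq\lambda\}\ll\lambda^d\int_{|v|\leq1/\lambda}|\langle f\circ n(v),f\rangle|\,dv\ll\lambda^d\int_{|v|\leq1/\lambda}(1+|v|)^{-2+\epsilon}dv\ll\lambda^{2-\epsilon}.\]

In the second case let $F$ correspond to $f$ as in (d). Since $d-\kappa>1$, the function $|v|^{1-\kappa}F(v)$ is integrable, so $\hat F$ is H\"older of exponent $1-\kappa$. Flatness forces $\hat F$ to vanish on $\{\xi_1=0,\ \xi_2\neq0\}$, and hence at $0$. Thus $|\hat F(\xi)|\ll|\xi|^{1-\kappa}$, and $\nu_f\{|\xi|\leq\lambda\}\ll\lambda^2$.
\end{proof}

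\section{Estimates via geodesic renormalization}\label{secrenorm}
Let $f$ be as in Theorem \ref{A}. It is flat by Corollary \ref{tightflat}. Implied constants may depend on $f$.

\subsection{Renormalized solutions}
Choose a smooth function $0\leq\beta\leq1$ on $\R^d$, supported in $\{e^{-1}\leq|\xi|\leq e\}$, with $\sum_{j\in\Z}\beta(e^j\xi)=1$ for $\xi\neq0$. Put $\beta_*(\xi)=\sum_{j<0}\beta(e^j\xi)$. Note that
\[m(D)(\varphi\circ a^t)=(m(e^tD)\varphi)\circ a^t.\]
Using Proposition \ref{divide}, define for $j\geq0$
\[g_j=e^j\beta(D)(f\circ a^j),\qquad w_j=U^{-1}g_j,\qquad w_*=U^{-1}\beta_*(D)f.\]
Then $\beta(e^jD)f=e^{-j}g_j\circ a^{-j}=U(w_j\circ a^{-j})$. So for every $J\geq0$,
\begin{equation}\label{dec}
f=U\Big(w_*+\sum_{0\leq j\leq J}w_j\circ a^{-j}\Big)+\sum_{j>J}e^{-j}g_j\circ a^{-j}\qquad\text{in }L^2.
\end{equation}

Lemma \ref{low} gives $\|g_j\|_2\ll_\epsilon e^{\epsilon j}$. We also have
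\begin{equation}\label{crude}
\|g_j\|_{W^s}\ll_se^j.
\end{equation}
Indeed, commute the derivatives past $\beta(D)$ by \eqref{comm}, and order them so that those along $\mathfrak n$ stand on the left. These are absorbed by the compactly supported multipliers. The remaining derivatives of $f\circ a^j$ are bounded uniformly in $j\geq0$, by \eqref{Ad}.

Interpolation now gives $\|g_j\|_{W^s}\ll_{s,\epsilon}e^{\epsilon j}$ for all $s$ and $\epsilon>0$. By Proposition \ref{divide},
\begin{equation}\label{subexp}
\|w_j\|_2\ll_\epsilon e^{\epsilon j}.
\end{equation}

\begin{lem}\label{converge}
There is $w_\infty\in W^\infty$ such that $\|w_j-w_\infty\|_{W^s}\ll_se^{-cj/4}$ for all $s$.
\end{lem}
\begin{proof}
Take $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-e,e]$, and put
\[q(t)=e^t\chi(D_1)(f\circ a^t)\qquad(t\geq0).\]
Then $g_j=\beta(D)q(j)$ and $\|q(t)\|_2=e^t\|\chi(e^tD_1)f\|_2$. The operators $e^t\chi(e^tD_1)U$ are uniformly bounded on $L^2$. So \eqref{dec} with $J=\lfloor t\rfloor$ and \eqref{subexp} give
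\begin{equation}\label{qgrowth}
\|q(t)\|_2\ll_\epsilon e^{\epsilon t}.
\end{equation}

The Casimir operator $\Box=Y^2+Y+U\Ub$ of $H\cong PSL_2(\R)$ commutes with $a^t$ and with $\chi(D_1)$. Since $(U\Ub f)\circ a^t=e^{-t}U((\Ub f)\circ a^t)$, we obtain the equation
\[q''-q'-\Box q=E(t),\qquad E(t)=-U\chi(D_1)\big((\Ub f)\circ a^t\big).\]
Now $\|E(t)\|_2^2\ll\nu_{\Ub f}\{|\xi_1|\leq Ce^{-t}\}$ for a constant $C$. Hence $\|E(t)\|_2\ll e^{-ct/2}$ by \eqref{mix}.

By Bargmann's classification and the spectral gap, the spectrum of $\Box$ on $L_0^2$ lies in
\[(-\infty,-\lambda_0]\cup\{0\}\cup[2,\infty)\]
for some $\lambda_0>0$. Project the equation to the spectral subspace of a bounded subset of one of these three sets. There it factors as
\[(\partial_t-s_+)(\partial_t-s_-)q=E,\qquad s_\pm=\tfrac12\pm\sqrt{\tfrac14+\Box},\]
where $s_\pm$ are bounded normal operators and $\operatorname{Re}s_+\geq\frac12$. On this subspace $q$ and $q''-q'$ grow subexponentially, hence so does $q'$. A nonzero solution of $y'=s_+y$ grows at least like $e^{t/2}$. Therefore
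\[q'(t)-s_-q(t)=p(t):=-\int_t^\infty e^{s_+(t-t')}E(t')\,dt',\qquad\|p(t)\|_2\ll e^{-ct/2}.\]
There are three cases.
\begin{itemize}
\item If $\Box\leq-\lambda_0$, then $\operatorname{Re}s_-$ is bounded below by a positive constant. By \eqref{qgrowth}, $q(t)=-\int_t^\infty e^{s_-(t-t')}p(t')\,dt'=O(e^{-ct/2})$.
\item If $\Box=0$, then $s_-=0$ and $q'=p=O(e^{-ct/2})$.
\item If $\Box\geq2$, then $s_-\leq-1$ and $q(t)=e^{s_-t}q(0)+\int_0^te^{s_-(t-t')}p(t')\,dt'=O(e^{-ct/2})$.
\end{itemize}
These bounds do not depend on the bounded subset. Hence $\|q(t+1)-q(t)\|_2\ll e^{-ct/2}$, and so $\|g_{j+1}-g_j\|_2\ll e^{-cj/2}$. Interpolating with \eqref{crude} gives $\|g_{j+1}-g_j\|_{W^s}\ll_se^{-cj/4}$ for all $s$. Now apply Proposition \ref{divide} to $g_{j+1}-g_j$.
\end{proof}

The limit $w_\infty$ comes from the discrete series of $H$ with $\Box=0$. As for horocycle flows \cite{FF}, it can make the ergodic integrals grow only logarithmically. We use tightness a second time to exclude it.

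\begin{lem}\label{zero}
We have $w_\infty=0$.
\end{lem}
\begin{proof}
Let $T=e^J$ with $J\geq1$ an integer, and put $B_J(w)=\sum_{j=0}^Jw\circ a^{-j}$. By \eqref{dec} and Lemma \ref{converge},
\begin{equation}\label{birk}
\big\|S_Tf-B_J(w_\infty)\circ u^T+B_J(w_\infty)\big\|_2\ll1.
\end{equation}
If $w$ has spectrum in $\{e^{-2}\leq|\xi|\leq e^2\}$, then the functions $w\circ a^{-j}$ have spectra in lacunary annuli. The Littlewood--Paley inequality, transferred from $\R^d$ to the action of $\exp\mathfrak n$ \cite{Cal}, gives
\[\|B_J(w)\|_p\ll\sqrt J\,\|w\|_p\qquad(p=2,4).\]
Choose a smooth $\tilde\beta$ supported in that annulus and equal to $1$ on the support of $\beta$. Then $w_\infty$ is an $L^2$-limit of functions $\tilde\beta(D)w'$ with $w'$ bounded. So the functions $|B_J(w_\infty)|^2/J$ are uniformly integrable. By \eqref{birk}, so are the functions $|S_Tf|^2/J$. Tightness now implies $\|S_Tf\|_2^2=o(J)$.

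On the other hand, $\sum_j\beta(e^j\xi)^2\leq1$, so
\[\|S_Tf\|_2^2\geq\sum_{j=0}^J\|\beta(e^jD)S_Tf\|_2^2=\sum_{j=0}^J\big\|w_j\circ u^{e^{J-j}}-w_j\big\|_2^2=2J\|w_\infty\|_2^2+o(J).\]
The last equality uses $w_j\to w_\infty$ and the mixing of $u^t$. Hence $w_\infty=0$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
By Lemmas \ref{converge} and \ref{zero}, $\|w_j\|_{W^s}\ll_se^{-cj/4}$ for all $s$. So the series
\[h=w_*+\sum_{j\geq0}w_j\circ a^{-j}\]
converges in $L^2$. Letting $J\to\infty$ in \eqref{dec}, we get $S_Tf=h\circ u^T-h$. By ergodicity, any measurable transfer function differs from $h$ by a constant.

Suppose that $X$ is compact. The Sobolev embedding theorem shows that $w_*$ is smooth and that $\|w_j\|_{C^1}\ll e^{-cj/4}$. The map $a^{-j}$ has Lipschitz constant $O(e^j)$. Therefore
\[|h(x)-h(y)|\ll\sum_{j\geq0}e^{-cj/4}\min\{1,e^j\dist(x,y)\}\ll\dist(x,y)^{c/4}.\]
This completes the proof. \qed

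\subsection{A counterexample for $n=2$}
\begin{prop}\label{example}
On $X=PSL_2(\R)/PSL_2(\Z)$ there is a measurable coboundary $f\in C_b^\infty(X)$ that has no integrable transfer function.
\end{prop}
\begin{proof}
View $X$ as the space of unimodular lattices $\Lambda\subset\R^2$, and let $u^t(v_1,v_2)=(v_1,v_2+tv_1)$. Let $E=v_1\partial_1+v_2\partial_2$. Choose an odd smooth function $F_0$, supported in a small neighborhood of $\pm(0,1)$, such that $F=EF_0$ satisfies $F(0,1)\neq0$. Put
\[f(\Lambda)=\sum_{v\in\Lambda}\partial_2F(v),\qquad h(\Lambda)=\sum_{v\in\Lambda\setminus\{0\}}\frac{F(v)}{v_1}.\]
The function $h$ is defined on the invariant conull set of lattices without nonzero vertical vectors, and there $S_Tf=h\circ u^T-h$.

We have $\partial_2F=(E+1)\partial_2F_0$, and $E$ commutes with the linear action of $SL_2(\R)$. So $f$ and each of its Lie derivatives have the form $\sum_{v\in\Lambda}(E+1)\varphi(v)$ with $\varphi\in C_c^\infty(\R^2)$. For $\Lambda$ outside a compact set, only the multiples of a shortest vector $v_0$ contribute. The sum is then a Riemann sum, equal to
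\[|v_0|^{-1}\int_\R(s\partial_s+1)\big[\varphi(sv_0/|v_0|)\big]\,ds+O(1)=O(1).\]
Hence $f\in C_b^\infty(X)$.

For $\Lambda$ near $\Z^2$ we have $h(\Lambda)=2F(v)/v_1$, where $v$ is the vector of $\Lambda$ close to $(0,1)$. Since $v_1$ is one of a system of local coordinates on $X$, the function $h$ is not integrable. Transfer functions are unique up to constants, so none is integrable.
\end{proof}

\end{document}
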